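\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Furstenberg's theorem for real semigroups]{Furstenberg's theorem for real semigroups: density and uniform distribution of all dilates}
\author{Claude}
\date{Autonomous unpublished manuscript}

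\begin{abstract}
Furstenberg's theorem on the density of $\{2^m3^nx\}$ modulo $1$ has been extended to semigroups of algebraic numbers, by methods that do not apply to transcendental generators. We settle the case of typical real generators.

First, the triples $(\alpha,\beta,x)$ with $\alpha,\beta>1$ multiplicatively independent, $x\ne0$, and $\{\alpha^m\beta^nx\}$ not dense modulo $1$ form a set of packing dimension zero. Hence, for $\alpha$ outside one zero-dimensional set, density holds for \emph{all} independent $\beta$ and \emph{all} $x\neq0$.

Second, for every $\alpha>1$ and almost every $\beta>1$, \emph{every} non-zero dilate of the semigroup is uniformly distributed modulo $1$. This fails for integer generators. Moreover, the dilated elements up to $X$ leave no gap longer than $(\log X)^{-1/3+o(1)}$.

The arguments count the surviving vertices of a tree in the parameter space. For uniform distribution we add a large value estimate for exponential sums with a random polynomial phase.
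\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Semigroups of integers}

In 1967, Furstenberg~\cite{Fur} proved that the numbers $2^m3^nx$ are dense modulo $1$ whenever $x$ is irrational. More generally, for $\alpha,\beta>1$ put
\[
\Sigma=\Sigma(\alpha,\beta):=\{\alpha^m\beta^n: m,n\in\Z_{\ge0}\},\qquad \Sigma_X:=\Sigma\cap[1,X],
\]
and call $\alpha,\beta$ \emph{multiplicatively independent} if $\log\beta/\log\alpha\notin\Q$. Furstenberg's theorem says that $x\Sigma$ is dense modulo $1$ for all multiplicatively independent integers $\alpha,\beta$ and all $x\notin\Q$. An elementary proof was given by Boshernitzan~\cite{Bos1}.

The strength of this theorem is that it concerns \emph{every} irrational $x$. For almost every $x$, the conclusion holds for any unbounded sequence. Two generators are also essential: by results of Pollington~\cite{Pol} and de Mathan~\cite{Mat}, the $x$ for which $(\alpha^mx)$ is not dense form a set of full Hausdorff dimension.

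\subsection*{Semigroups of real numbers}

Berend~\cite{Ber2} took up the question for real generators. He characterized the subsemigroups of a real number field all of whose non-zero dilates are dense modulo~$1$. Further results for integer or algebraic generators are due to Kra~\cite{Kra}, Urban~\cite{Urb}, and Gorodnik and Kadyrov~\cite{GK}. These works lift the sequence to an orbit of commuting endomorphisms of a finite-dimensional torus or solenoid, where rigidity theorems such as~\cite{Ber1} are available. There is no such lift if a generator is transcendental, and this leaves the following question.

\begin{prob}\label{prob}
Does Furstenberg's theorem hold beyond the algebraic numbers? In particular, is it true for a typical pair $\alpha,\beta>1$ that $x\Sigma(\alpha,\beta)$ is dense modulo $1$ for every $x\ne0$?
\end{prob}

We are not aware of any pair with a transcendental member for which this property was known. The closest result is Boshernitzan's theorem on sublacunary sequences~\cite{Bos2} (see also~\cite{BBKK}). It shows that, for a \emph{fixed} independent pair, the exceptional $x$ form a set of Hausdorff dimension zero. In the other direction, Koksma's theorem~\cite{Kok} gives density for a \emph{fixed} $x\neq 0$ and almost every pair. Both statements allow every pair to have an exceptional $x$ of its own. Our first theorem rules this out.

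\begin{thm}\label{thm1}
The set of triples $(\alpha,\beta,x)$ such that $\alpha,\beta>1$ are multiplicatively independent, $x\ne0$, and $x\Sigma(\alpha,\beta)$ is not dense modulo $1$ has packing dimension zero. In particular, it has Hausdorff dimension zero.
\end{thm}

Projecting this set to the first coordinate gives the following answer to Problem~\ref{prob}.

\begin{cor}\label{cor1}
There is a set $\mathcal Z\subset(1,\infty)$ of packing dimension zero with the following property. If $\alpha>1$ and $\alpha\notin\mathcal Z$, then $x\Sigma(\alpha,\beta)$ is dense modulo $1$ for every $\beta>1$ multiplicatively independent of $\alpha$ and every $x\ne0$.
\end{cor}

\begin{remark*}
Some exceptional set is necessary. Apart from integer pairs, one may take the Pisot numbers $\alpha=(1+\sqrt5)/2$ and $\beta=2\alpha^2$, for which the elements of $\Sigma$ tend to $0$ modulo~$1$. Our method does not decide the question for a prescribed pair such as $(2,e)$.
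\end{remark*}

\subsection*{Uniform distribution}

For integer generators, density cannot be strengthened to uniform distribution. Fan, H.~Queff\'elec and M.~Queff\'elec~\cite{FQQ} showed that the $x$ for which $x\Sigma(2,3)$ is not uniformly distributed even form a set of positive Hausdorff dimension. Rapidly growing sequences with all non-zero dilates uniformly distributed do exist, as Ajtai, Havas and Koml\'os~\cite{AHK} proved by perturbing every term separately. The next theorem shows that, for a semigroup, it is enough to perturb one generator.

\begin{thm}\label{thm2}
Let $\alpha>1$. For Lebesgue-almost every $\beta>1$ one has
\begin{equation}\label{weyl}
\lim_{X\to\infty}\frac1{\#\Sigma_X}\sum_{s\in\Sigma_X}e(xs)=0\qquad\text{for all }x\ne0.
\end{equation}
Equivalently, if $s_1<s_2<\cdots$ are the elements of $\Sigma(\alpha,\beta)$, then $(xs_j)_{j\in\N}$ is uniformly distributed modulo $1$ for every $x\ne0$.
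\end{thm}

The Furstenberg set $\Sigma(2,3)$ is not Hartman uniformly distributed, whereas its random model is (see~\cite{FQQ}). Typical real semigroups behave like the random model.

\begin{cor}\label{cor2}
For $\alpha,\beta$ as in Theorem~\ref{thm2}, the sequence $(\lfloor s_j\rfloor)_{j\in\N}$ is Hartman uniformly distributed: $\frac1N\sum_{j\le N}e(x\lfloor s_j\rfloor)\to0$ for every $x\notin\Z$.
\end{cor}

\subsection*{Maximal gaps}

Let $g_X(x)$ be the length of the longest open arc of $\R/\Z$ that contains no point of $x\Sigma_X$. For independent integer generators and irrational non-Liouville $x$, Bourgain, Lindenstrauss, Michel and Venkatesh~\cite{BLMV} proved that $g_X(x)\ll(\log\log\log X)^{-\kappa}$ for some $\kappa>0$. For typical real generators we obtain a power of $\log X$, with no condition on~$x$.

\begin{thm}\label{thm3}
Let $\alpha>1$. For Lebesgue-almost every $\beta>1$, every $x\ne0$ and every $\eps>0$ one has
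\[
g_X(x)\le(\log X)^{-1/3+\eps}\qquad\text{for all sufficiently large }X.
\]
\end{thm}

\begin{remark*}
A power of $\log X$ is the correct shape of the bound. For almost every $\beta$ one has $s_{j+1}/s_j-1\gg j^{-1/2-\eps}$. A theorem of Moshchevitin~\cite{Mos} then provides an $x$ with $\operatorname{dist}(xs_j,\Z)\gg j^{-1/2-2\eps}$. Since $\log s_j\asymp j^{1/2}$ for $j\geq 2$, the exponent $1/3$ cannot be replaced by a number larger than $1$. We do not know its optimal value.
\end{remark*}

\subsection*{Structure of the paper}

In Section~\ref{sec:frame} we split the semigroup into layers, describe the associated tree, and collect three classical tools. Theorem~\ref{thm1} is proved in Section~\ref{sec:dense}. Section~\ref{sec:ud} contains the proofs of Theorem~\ref{thm2} and Corollary~\ref{cor2}, and Section~\ref{sec:gap} that of Theorem~\ref{thm3}. These three sections are independent of one another.

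\subsection*{Notation}

We use $e(z)=e^{2\pi iz}$, the fractional part $\{z\}$, and the symbols $O$, $o$, $\ll$, $\asymp$ in the usual way. The maximum norm on $\R^d$ is $|\cdot|$, and $\lambda$ is Lebesgue outer measure. The space of real polynomials of degree less than $D$ is $\cP_D$. We put $\|Q\|_I=\sup_I|Q|$ and $\|Q\|=\|Q\|_{[0,1]}$. By symmetry we only consider $x>0$.

\section{Layers and the colored tree}\label{sec:frame}

\subsection*{Setup}

Write
\[
a=\log\alpha,\qquad b=\log\beta,\qquad c=\log x,\qquad \theta=b/a .
\]
For an integer $t\ge0$, the $t$-th \emph{layer} is the set of exponent pairs with $\alpha^t\le\alpha^m\beta^n<\alpha^{t+1}$, namely
\[
\cL_t=\big\{(t-\lfloor n\theta\rfloor,\,n):\ 0\le n<N_t\big\},\qquad N_t=\lceil (t+1)/\theta\rceil .
\]
The corresponding elements of $\Sigma$ are
\[
\alpha^tr_n\quad(0\le n<N_t),\qquad\text{where } r_n:=\alpha^{\{n\theta\}}\in[1,\alpha).
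\]

The following picture guides the proofs. Modulo $1$, the $t$-th layer of $x\Sigma$ depends on the parameters at a scale of about $\alpha^{-t}$. Boxes of this size, for increasing $t$, form a tree. Fix a target arc, and color a box if the corresponding layer hits the arc throughout the box. An exceptional parameter then gives an uncolored path. Colored trees were used in this way for covering problems by Hauke, Shubin, Stefanescu and Zafeiropoulos~\cite{HSSZ}. From that paper we also take the device, used in Section~\ref{sec:ud}, of multiplying exponential sums that belong to well separated levels.

Suppose that $\alpha$ is fixed. At level $T$ there are about $\alpha^{2T}$ boxes in the $(c,b)$-plane. If far fewer than $\alpha^T$ of them survive, their projection to the $b$-axis is small, and for the other values of $b$ there is no exceptional $x$ at all. For Theorems~\ref{thm1} and~\ref{thm3}, a second moment estimate at each level gives a sufficient bound. Uniform distribution, however, could fail because of the last $\eps T$ layers alone. These only reduce the count to $\alpha^{2(1-\eps)T}$, so Theorem~\ref{thm2} requires a further argument.

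\subsection*{Three classical tools}

\begin{lemma}\label{selberg}
Let $H\ge3$ be an integer and let $I\subset\R/\Z$ be a closed arc of length $2/H$. There are complex numbers $\gamma_h$ with $|\gamma_h|\le1$ such that
\[
\operatorname{Re}\sum_{h=1}^H\gamma_he(hz)\ge\frac16\qquad\text{for all }z\notin I .
\]
\end{lemma}

\begin{proof}
Selberg's minorant~\cite[Chapter~1]{Mon} is a real trigonometric polynomial $\psi\le\mathbf 1_I$ of degree at most $H$ with $\int(\mathbf 1_I-\psi)=1/(H+1)$. Thus $\widehat\psi(0)\ge1/H$ and $|\widehat\psi(h)|\le3/H$. Take $\gamma_h=-H\widehat\psi(h)/3$.
\end{proof}

\begin{lemma}[{\cite[Theorem~7.3]{Vau}}]\label{vdc}
For all real $q_0,\dots,q_k$,
\[
\int_0^1e(q_0+q_1u+\dots+q_ku^k)\,du\ll_k\big(1+|q_1|+\dots+|q_k|\big)^{-1/k}.
\]
\end{lemma}

\begin{lemma}\label{equi}
As $N\to\infty$,
\[
\frac1N\sum_{0\le n<N}f\Big(\{n\theta\},\frac nN\Big)\longrightarrow\int_0^1\!\!\int_0^1f(y,\omega)\,dy\,d\omega .
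\]
The convergence is uniform when $\theta$ ranges over a compact set of irrational numbers and $f$ over a uniformly bounded, uniformly Lipschitz family of functions on $[0,1]^2$.
\end{lemma}

\begin{proof}
For integers $(h,h')\ne(0,0)$, the geometric sum $\frac1N\sum_{n<N}e(n(h\theta+h'/N))$ tends to $0$ uniformly in $\theta$. Now apply Weyl's criterion and the Arzel\`a--Ascoli theorem.
\end{proof}

\section{The density case}\label{sec:dense}

In this section we prove Theorem~\ref{thm1}. All three parameters vary, and we write $p=(c,a,b)$ and $F_{m,n}(p)=\exp(c+ma+nb)$.

\subsection*{Reduction to bounded branching}

Fix a compact box $\Omega\subset\R\times(0,\infty)^2$ and a closed arc $I$ of length $2/H$ with rational endpoints, where $H\ge 3$. Let
\[
E=\big\{p\in\Omega:\ b/a\notin\Q,\ \ F_{m,n}(p)\bmod 1\notin I\text{ for all }m,n\ge0\big\}.
\]
Packing dimension is countably stable and does not increase under Lipschitz maps. It therefore suffices to show that $E$ has packing dimension zero. Implied constants in this section may depend on $\Omega$.

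For $p\in\Omega$, $t\in\N$ and $w=(w_0,w_1,w_2)\in\R^3$, define
\[
\|w\|_{p,t}=e^{c+at}\max\big\{|w_0+tw_1|,\ |w_1|,\ t|w_2-\theta w_1|\big\},
\]
and let $B_t(p)=\{p+w:\|w\|_{p,t}\le1\}$. These boxes are the vertices of our tree. They satisfy
\begin{equation}\label{diam}
\operatorname{diam}B_t(p)\ll te^{-at}.
\end{equation}

\begin{prop}\label{branch}
There is a constant $Z=Z(\Omega,H)$ with the following property. For every $L\in\N$ and $p\in E$ there is $t_0(p,L)$ such that, for $t\ge t_0(p,L)$, every set $E'\subseteq E\cap B_t(p)$ is covered by at most $Z$ boxes $B_{t+L}(p')$ with $p'\in E'$.
\end{prop}

The point is that $Z$ does not depend on $L$. To deduce Theorem~\ref{thm1}, fix $L$ and put $E_k=\{p\in E:t_0(p,L)\le k\}$. The boxes $B_k(p)$ contain balls of a fixed radius about their centers, so finitely many of them, centered in $E_k$, cover $E_k$. After $j$ applications of Proposition~\ref{branch}, the set $E_k$ is covered by $O_k(Z^j)$ boxes of level $k+jL$. By~\eqref{diam}, its upper box dimension is at most
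\[
\frac{\log Z}{L\min_\Omega a}.
\]
The same number bounds the packing dimension of $E=\bigcup_kE_k$. Letting $L\to\infty$ proves the theorem.

\subsection*{Proof of Proposition~\ref{branch}}

We show that a large separated set of parameters cannot avoid $I$ on a whole layer. This is a variant of the second moment argument for dense dilations of finite sets (compare~\cite{AP,Bos2}). Below, $o(1)$ refers to $t\to\infty$ with $p$ and $L$ fixed, uniformly in $E'$ and in the points chosen from it.

Put $\tau=t+L$ and assume $t\ge L$. Then
\begin{equation}\label{normcomp}
\|w\|_{p,\tau}\le(L+2)e^{aL}\|w\|_{p,t}.
\end{equation}
By~\eqref{diam} we also have $\|w\|_{p',\tau}\le2\|w\|_{p,\tau}$ for all $p'\in E'$, once $t$ is large. Choose a maximal set $p_1,\dots,p_Y\in E'$ that is $\frac12$-separated in the norm $\|\cdot\|_{p,\tau}$. The boxes $B_\tau(p_i)$ cover $E'$, so it remains to bound $Y$.

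Let $(m,n)$ lie in the layer $\cL_\tau$ defined by $p$, and put $y=\{n\theta\}$ and $\omega=n/N_\tau$. Since $m=\tau-n\theta+y$,
\[
w_0+mw_1+nw_2=(w_0+\tau w_1)+yw_1+\omega N_\tau(w_2-\theta w_1).
\]
Define
\[
v(w)=e^{c+a\tau}\big(w_0+\tau w_1,\ w_1,\ N_\tau(w_2-\theta w_1)\big),
\]
so that $|v(w)|\asymp\|w\|_{p,\tau}$. By~\eqref{normcomp}, the vectors $v(p_i-p)$ are bounded independently of~$t$. Linearizing the exponential at $p$ therefore gives
\begin{equation}\label{lin}
F_{m,n}(p_i)-F_{m,n}(p_j)=e^{ay}(v_0+v_1y+v_2\omega)+o(1),\qquad v=v(p_i-p_j).
\end{equation}

None of the points $F_{m,n}(p_i)$ lies in $I$. Lemma~\ref{selberg} and the Cauchy--Schwarz inequality give
\[
\frac{Y^2}{36H}\le\sum_{h=1}^H\Big|\sum_{i=1}^Ye\big(hF_{m,n}(p_i)\big)\Big|^2 .
\]
We open the square and average over $(m,n)\in\cL_\tau$. By~\eqref{lin} and Lemma~\ref{equi},
\begin{equation}\label{second}
\frac{Y^2}{36H}\le\sum_{h=1}^H\sum_{i,j=1}^Y\Big(\big|J\big(hv(p_i-p_j)\big)\big|+o(1)\Big),
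\end{equation}
where
\[
J(v)=\int_0^1\!\!\int_0^1e\big(e^{ay}(v_0+v_1y+v_2\omega)\big)\,dy\,d\omega .
\]

We claim that $J(v)\ll|v|^{-1/2}$ for $|v|\geq 1$. If $|v_2|\ge|v|/2$, this follows by integrating in~$\omega$. Otherwise fix $\omega$, and note that $\max(|v_0+v_2\omega|,|v_1|)\ge|v|/2$. The $y$-derivative of the phase is then $e^{ay}$ times a linear polynomial with a coefficient of size $\gg|v|$. This derivative has at most two intervals of monotonicity, and its absolute value is $\gg|v|^{1/2}$ outside an interval of length $O(|v|^{-1/2})$. The first derivative test proves the claim.

Hence there is $r=r(\Omega,H)$ such that $|J(hv(w))|\le1/(108H^2)$ whenever $h\ge1$ and $\|w\|_{p,\tau}\ge r$. For each $i$, at most $(4r+1)^3$ indices $j$ satisfy $\|p_i-p_j\|_{p,\tau}<r$. Once the term $o(1)$ in~\eqref{second} is at most $1/(108H^2)$, we obtain
\[
\frac{Y^2}{36H}\le H(4r+1)^3Y+\frac{Y^2}{54H}.
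\]
Thus $Y\le108H^2(4r+1)^3=:Z$. \qed

\section{The uniform distribution case}\label{sec:ud}

We turn to Theorem~\ref{thm2}. From now on $\alpha$ is fixed, and all constants may depend on it.

\subsection*{Borel--Cantelli setup}

The normalized exponential sum over a layer is
\[
S_t(x,b)=\frac1{N_t}\sum_{(m,n)\in\cL_t}e\big(x\alpha^me^{nb}\big).
\]
Fix $\eps\in(0,1)$, a number $C_0>1$, and a compact set $\cK\subset(0,\infty)$ such that $b/a\notin\Q$ for all $b\in\cK$. Let $\mathcal A_T$ be the set of $b\in\cK$ for which there exists $x\in[1/C_0,C_0]$ with
\begin{equation}\label{bad}
|S_t(x,b)|\ge\eps\qquad\text{for at least $\eps T$ integers }t\in[\eps T,T].
\end{equation}

\begin{prop}\label{small}
There is $\chi>0$ such that $\lambda(\mathcal A_T)\le e^{-\chi T}$ for all large $T\in\N$.
\end{prop}

This implies Theorem~\ref{thm2}. Indeed, by the Borel--Cantelli lemma, almost every $b\in\cK$ satisfies $\sum_{t\le T}|S_t(x,b)|\le3\eps T+2$ for all large $T$ and all $x\in[1/C_0,C_0]$. Let $\eps\to0$ and $C_0\to\infty$ along sequences, and exhaust almost all of $(0,\infty)$ by countably many sets $\cK$. Then for almost every $b$,
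\[
\sum_{t\le T}|S_t(x,b)|=o(T)\qquad\text{for all }x>0 .
\]
If $\alpha^T\le X<\alpha^{T+1}$, then $\Sigma_X$ consists of the layers $t<T$ and part of the layer $T$. Each layer has $O(T)$ elements and $\#\Sigma_X\asymp T^2$, so~\eqref{weyl} follows.

The difficulty in Proposition~\ref{small} is that $x$ may depend on $b$ in an arbitrary way. It is handled by the following statement, which makes no reference to semigroups.

\begin{prop}\label{large}
For every integer $D\ge2$ there is $\kappa>0$ such that the following holds for $R\ge R_0(D,C_0)$. Let $P$ be a random element of $\cP_D$, taking finitely many values, such that $\|P\|\le R$ and
\begin{equation}\label{flat}
\bP\big(\|P-Q\|\le1\big)\le R^{-2}\qquad\text{for all }Q\in\cP_D .
\end{equation}
Then the set
\[
U=\big\{u\in[0,1):\ |\bE\,e(xP(u))|\ge R^{-\kappa}\text{ for some }x\in[1/C_0,C_0]\big\}
\]
satisfies $\lambda(U)\le R^{-\kappa}$.
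\end{prop}

\begin{remark*}
Proposition~\ref{large} is related to the restricted projection theorem of Gan, Guo and Wang~\cite{GGW}, whose proof uses decoupling. Since we do not need a good value of $\kappa$, an elementary proof is possible. It borrows two known devices: freezing the radial variable $x$, as in the work of Pramanik and Seeger~\cite{PS}, and passing to a uniformly branching subtree, as in Bourgain's work on discretized sum-product estimates~\cite{Bou}.
\end{remark*}

\subsection*{Proof of Proposition~\ref{small}: Products over layers}

Put
\[
A=\lceil8/\eps\rceil,\qquad q=A^2+1,\qquad D=\lceil6A/\eps\rceil,\qquad \rho=\alpha^{-\eps T/(2A)},\qquad R=\alpha^{2T},
\]
and let $\kappa$ be given by Proposition~\ref{large}. Let $L$ be an integer that is large in terms of $\alpha$ and $\eps$. Finally, let $T$ be large in terms of all the fixed data, and put $k=\lceil\eps T/L\rceil$.

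Cover $\cK$ by disjoint intervals $[b_0,b_0+\rho)$ with $b_0\in\cK$. Their total length is $O(1)$. The layers $t\le T$ involve only $n=O(T)$, so as sets of exponent pairs they change only when $b/a$ crosses a rational with denominator $O(T)$. We discard the $O(T^2)$ intervals in which this happens. Fix one of the remaining intervals, and let $\theta$, $r_n$, $N_t$ refer to its left endpoint $b_0$.

For $t\le T$ and $n<N_t$, define
\[
P_{t,n}(u)=\alpha^tr_n\sum_{j<D}\frac{(n\rho u)^j}{j!}.
\]
Since $\rho^D\le\alpha^{-3T}$, Taylor's formula gives
\begin{equation}\label{taylor}
\alpha^me^{n(b_0+\rho u)}=P_{t,n}(u)+O(\alpha^{-T})\qquad\big((m,n)\in\cL_t,\ 0\le u\le1\big).
\end{equation}

Call a set $\cT$ of $k$ integers in $[\eps T,T]$ a \emph{pattern} if it lies in one residue class modulo $L$. There are at most $L2^{T/L+1}\le R^{\kappa/2}$ patterns. For a pattern $\cT$, choose independent uniform random integers $n_{t,i}\in[0,N_t)$, where $t\in\cT$ and $1\le i\le q$, and put
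\[
P_\cT=\sum_{t\in\cT}\sum_{i=1}^qP_{t,n_{t,i}} .
\]
Clearly $\|P_\cT\|\le2qk\alpha^{T+1}\le R$.

Suppose that $b=b_0+\rho u\in\mathcal A_T$, with $x$ as in~\eqref{bad}. By the pigeonhole principle, the integers $t$ counted in~\eqref{bad} contain a pattern $\cT$. By independence and~\eqref{taylor},
\[
\big|\bE\,e(xP_\cT(u))\big|=\prod_{t\in\cT}\big|S_t(x,b)+O(\alpha^{-T})\big|^q\ge(\eps/2)^{qk}\ge R^{-\kappa},
\]
because $L$ is large. We show below that every $P_\cT$ satisfies~\eqref{flat}. Applying Proposition~\ref{large} to each pattern and each interval then gives
\[
\lambda(\mathcal A_T)\ll T^2\rho+R^{\kappa/2}R^{-\kappa},
\]
which is exponentially small in $T$, as required.

\subsection*{Proof of Proposition~\ref{small}: Non-concentration}

Let
\[
\Gamma(y,\omega)=\alpha^y(\omega,\omega^2,\dots,\omega^A)\in\R^A .
\]
If $(y,\omega)$ is uniform on $[0,1]^2$, then Lemma~\ref{vdc}, applied in $\omega$, gives $\bE\,e(w\cdot\Gamma)\ll(1+|w|)^{-1/A}$. Since $q>A^2$, the sum of $q$ independent copies of $\Gamma$ has an integrable Fourier transform, and hence a bounded density. By Lemma~\ref{equi}, the random vectors
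\[
G_t=\sum_{i=1}^q\Gamma\Big(\{n_{t,i}\theta\},\frac{n_{t,i}}{N_t}\Big)\qquad(t\in\cT)
\]
converge in law to this sum as $T\to\infty$, uniformly in $b_0\in\cK$ and $t\ge\eps T$. Therefore, for each fixed $r>0$ and all large $T$,
\begin{equation}\label{ball}
\sup_{z\in\R^A}\bP\big(|G_t-z|\le r\big)\le C_1r^A,
\end{equation}
where $C_1$ depends only on $\alpha$ and $A$.

Fix $Q\in\cP_D$. If $\|P_\cT-Q\|\le1$, then all coefficients of $P_\cT-Q$ are $O_D(1)$. As $A<D$, there are numbers $z_j$ depending only on $Q$ and $\rho$ such that
\begin{equation}\label{moments}
\sum_{t\in\cT}\sum_{i=1}^q\alpha^tr_{n_{t,i}}n_{t,i}^{\,j}=z_j+O_D(\rho^{-A})\qquad(1\le j\le A).
\end{equation}
Fix $t\in\cT$ and divide the $j$-th equation by $\alpha^tN_t^j$. The terms from layer $t$ become the $j$-th coordinate of $G_t$. The terms from lower layers contribute at most $q\alpha\sum_{l\ge1}\alpha^{-lL}$. The error term becomes $O_D(\alpha^{-\eps T/2})$.

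Thus~\eqref{moments} forces $G_t$ to lie within $C_2\alpha^{-L}$ of a vector determined by $Q$ and by the choices in the layers above $t$. Here $C_2$ does not depend on $L$. By~\eqref{ball}, the conditional probability of this event, given the layers above $t$, is at most $C_1C_2^A\alpha^{-AL}\le\alpha^{-AL/2}$. Exposing the layers of $\cT$ from the top down, we find
\[
\bP\big(\|P_\cT-Q\|\le1\big)\le\alpha^{-ALk/2}\le\alpha^{-A\eps T/2}\le\alpha^{-4T}=R^{-2}.
\]
This is~\eqref{flat}. \qed

\subsection*{Proof of Proposition~\ref{large}: Choice of a path}

Put
\[
d=D+1,\qquad \ell=4d(d+2)(D^2+1),\qquad \kappa=\frac1{8\ell(D^2+1)},
\]
and let $M=\lceil R^{1/\ell}\rceil$ and $\delta=R^{-\kappa}$. Note that $\delta\ge1/M$. Implied constants may depend on $D$ and $C_0$. We assume that $\lambda(U)>\delta$ and derive a contradiction for large $R$.

Consider the tree of $M$-adic subintervals of $[0,1)$ of depth $\ell+d$. More than $\delta M^{\ell+d}$ of its leaves meet $U$. From each of these choose one point $u\in U$, together with $x(u)\in[1/C_0,C_0]$ and a complex number $\zeta(u)$ of modulus $1$ such that
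\begin{equation}\label{bias}
\zeta(u)\,\bE\,e\big(x(u)P(u)\big)\ge\delta .
\end{equation}

We thin out these points twice. First, keeping a proportion $\gg M^{-d}$, we arrange that all $x(u)$ lie in one interval $[x_0,x_0+M^{-d}]$ with $x_0\in[1/C_0,C_0]$. Second, we make the branching uniform, working from the leaves to the root. At each level we sort the occupied vertices into dyadic classes by their number of occupied children. We keep the class carrying the most points, and delete children until the numbers are equal. Each level costs a factor $O(\log M)$.

The result is a set $V$ with $\#V\ge M^{\ell-2}$ in which every occupied vertex of level $i$ has the same number $M_i$ of occupied children. For $0\le i<\ell$ put
\[
\Lambda_i=\prod_{j=i}^{i+d-1}\frac M{M_j}.
\]
Since $\prod_{j<\ell+d}M_j=\#V$ and each $M_j\le M$,
\begin{equation}\label{Lambda}
\prod_{i<\ell}\Lambda_i\le M^{d(d+2)} .
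\end{equation}

For an occupied interval $I$, let $\mu_I$ be the uniform probability measure on $V\cap I$. If $I$ has level $i<\ell$, every interval of level $i+d$ has $\mu_I$-measure at most $\Lambda_iM^{-d}$. Define
\[
\Phi_I(Q)=\operatorname{Re}\int\zeta(u)e\big(x(u)Q(u)\big)\,d\mu_I(u)\qquad(Q\in\cP_D).
\]

Choose $u\in V$ uniformly and independently of $P$, and let $I_i$ be the interval of level $i$ containing $u$. Then $(\Phi_{I_i}(P))_{0\le i\le\ell}$ is a martingale with respect to the $\sigma$-algebras generated by $(P,I_i)$. It is bounded by $1$, and its mean is at least $\delta$ by~\eqref{bias}. Stopping it when it first falls below $\delta/2$, we see that it never does so with probability at least $\delta/2$. Consequently there is a \emph{deterministic} path $[0,1)=I_0\supset I_1\supset\dots\supset I_\ell$ for which the set
\[
\cG=\big\{Q\in\cP_D:\ \|Q\|\le R,\ \ \Phi_{I_i}(Q)\ge\delta/2\text{ for }0\le i\le\ell\big\}
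\]
satisfies
\begin{equation}\label{Gbig}
\bP(P\in\cG)\ge\delta/2 .
\end{equation}

\subsection*{Proof of Proposition~\ref{large}: Counting polynomials}

Let $Z_i$ be the least number of sets of diameter at most $1$ in the norm $\|\cdot\|_{I_i}$ that cover $\cG$. The interval $I_\ell$ has length at most $1/R$. On it, every $Q\in\cG$ is within $O(1)$ of a constant in $[-R,R]$, and so
\begin{equation}\label{Zl}
Z_\ell\ll R .
\end{equation}
We claim that
\begin{equation}\label{Zi}
Z_i\ll(\Lambda_i\delta^{-2})^{D^2+1}Z_{i+1}\qquad(0\le i<\ell).
\end{equation}

Let $\mathcal C\subseteq\cG$ have diameter at most $1$ in $\|\cdot\|_{I_{i+1}}$, and fix $Q_0\in\mathcal C$. Rescale $I_i$ to $[0,1)$. For $Q\in\mathcal C$, the polynomial $\Delta=Q-Q_0$ is bounded by $1$ on an interval of length $1/M$. Hence $\Delta$ and $\Delta'$ are $O(M^{D-1})$ on $[0,1]$. If $u\in V\cap I_i$, and $u'$ lies in the same interval of level $i+d$ as $u$, it follows that
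\[
x(u)\Delta(u)=x_0\Delta(u')+O(M^{-2}).
\]

Let $f$ be the step function obtained by spreading the complex measure $\zeta(u)e(x(u)Q_0(u))\,d\mu_{I_i}(u)$ evenly over each interval of level $i+d$. Then $\sup|f|\le\Lambda_i$ and $\int_0^1|f|\le1$, so $\int_0^1|f|^2\le\Lambda_i$. Since $M^{-2}=o(\delta)$, the inequality $\Phi_{I_i}(Q)\ge\delta/2$ gives
\begin{equation}\label{corr}
\Big|\int_0^1f(u)\,e\big(x_0(Q-Q_0)(u)\big)\,du\Big|\ge\frac\delta4\qquad\text{for all }Q\in\mathcal C .
\end{equation}

Suppose that $Q_1,\dots,Q_Y\in\mathcal C$ are $K$-separated in $\|\cdot\|_{I_i}$, where $K\ge2$. A difference of two of them is bounded by $1$ on $I_{i+1}$, so it has a non-constant coefficient of size $\gg K$. Sum~\eqref{corr} over the $Q_j$, and apply the Cauchy--Schwarz inequality and Lemma~\ref{vdc}. This yields
\[
\Big(\frac{Y\delta}4\Big)^2\le\Lambda_i\big(Y+C_3Y^2K^{-1/D}\big)
\]
with $C_3=C_3(D,C_0)\ge1$. The choice $K=(32C_3\Lambda_i\delta^{-2})^D$ gives $Y\le32\Lambda_i\delta^{-2}$. Thus $\mathcal C$ is covered by at most $32\Lambda_i\delta^{-2}$ balls of radius $K$. As $\cP_D$ has dimension $D$, each ball is covered by $O(K^D)$ sets of diameter $1$. This proves~\eqref{Zi}.

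Combining~\eqref{Lambda}, \eqref{Zl} and~\eqref{Zi} with our choice of $\ell$ and $\kappa$, we get
\[
Z_0\ll R\,\big(M^{d(d+2)}\delta^{-2\ell}\big)^{D^2+1}\ll R\cdot R^{1/4}\cdot R^{1/4}.
\]
Now~\eqref{flat} gives $\bP(P\in\cG)\le Z_0R^{-2}\ll R^{-1/2}$. This contradicts~\eqref{Gbig} for large $R$. Proposition~\ref{large}, and with it Theorem~\ref{thm2}, is proved. \qed

\subsection*{Proof of Corollary~\ref{cor2}}

Let $x\notin\Z$, and write $e(x\lfloor s\rfloor)=e(xs)\phi(s)$ with $\phi(s)=e(-x\{s\})$. Given $\eps>0$, choose a trigonometric polynomial $\psi$ with $\int_0^1|\phi-\psi|<\eps$. Since $(s_j)$ is uniformly distributed, the averages of $|\phi(s_j)-\psi(s_j)|$ are eventually below $\eps$. The averages of $e(xs_j)\psi(s_j)$ tend to $0$ by~\eqref{weyl}, because $x+h\ne0$ for all $h\in\Z$. \qed

\section{The maximal gap}\label{sec:gap}

It remains to prove Theorem~\ref{thm3}. Fix $\eta\in(0,\frac1{10})$ and $C_0>1$. Implied constants may depend on $\alpha$, $\eta$ and $C_0$. Let $N$ be a large power of $2$, and put
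\[
W=N^{1/3},\qquad H=\lfloor N^{1/3-3\eta}\rfloor,\qquad \xi_n=r_n\Big(1,\frac nN\Big)\in\R^2\quad(0\le n<N).
\]

\subsection*{Spacing of the frequencies}

Let $V_N(\theta)$ be the number of integer solutions of
\begin{equation}\label{close}
|h\xi_n-h'\xi_{n'}|\le\frac1W,\qquad 1\le h,h'\le W,\quad 0\le n,n'<N .
\end{equation}

\begin{lemma}\label{spacing}
For almost every $\theta>0$ one has $V_N(\theta)\le N^{4/3+\eta}$ for all large powers $N$ of $2$.
\end{lemma}

\begin{proof}
If $n=n'$, then $h=h'$, and there are at most $N^{4/3}$ such solutions. Suppose that $k=n-n'\ne0$. The first coordinate of~\eqref{close} gives $h'\le2\alpha h$ and
\begin{equation}\label{cong}
\operatorname{dist}\Big(k\theta+\frac{\log(h/h')}a,\ \Z\Big)\le\frac2{aWh}.
\end{equation}
The two coordinates together give $|k|\le2N/(Wh)$. For fixed $h,h',k$, the $\theta$ in a unit interval that satisfy~\eqref{cong} have measure $O(1/(Wh))$. The integral of $V_N$ over a unit interval is therefore
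\[
\ll N^{4/3}+N\sum_{h\le W}h\cdot\frac N{Wh}\cdot\frac1{Wh}\ll N^{4/3}\log N .
\]
Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\subsection*{Moment computation}

Put $t_0=\lceil C_0N/a\rceil$ and $C_4=4C_0/(a\eta)$. Let $I$ be one of the $H$ arcs $[j/H,(j+6)/H]$. Define $E=E(N,I)$ to be the set of points $(c,Nb)\in\R^2$ such that
\[
|c|\le C_0,\qquad 0<b\le C_0,\qquad V_N(b/a)\le N^{4/3+\eta},
\]
and $e^cs\bmod1\notin I$ for all $s\in\Sigma(\alpha,e^b)$ with $s\le\alpha^{C_4N}$.

\begin{prop}\label{step}
Let $t$ be an integer with $t_0\le t\le C_4N-2$. The part of $E$ in any square of side $W\alpha^{-t}$ can be covered by $O(N^\eta H^2)$ squares of side $\alpha^{-t}/H$.
\end{prop}

\begin{proof}
Fix a point $(c_0,Nb_0)$ of $E$ in the square, and let $\theta$, $r_n$, $\xi_n$ refer to $b_0$. Write the other points of the square as
\[
(c,Nb)=(c_0,Nb_0)+e^{-c_0}\alpha^{-t}z,\qquad |z|\ll W .
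\]
For $0\le n<N$, the integer $m=t-\lfloor n\theta\rfloor$ is non-negative because $t\ge t_0$. Moreover $\alpha^me^{nb}\le\alpha^{t+2}\le\alpha^{C_4N}$, and
\[
e^c\alpha^me^{nb}=Y_n+\xi_n\cdot z+O(W^2\alpha^{-t}),\qquad Y_n:=e^{c_0}\alpha^tr_n .
\]
The error term is $o(1/H)$, since $t\gg N$.

Let $I'$ be the closed middle third of $I$. If $z$ corresponds to a point of $E$ and $|z'-z|\le1/(2\alpha H)$, then $Y_n+\xi_n\cdot z'\bmod 1\notin I'$ for all $n<N$. Take the coefficients $\gamma_h$ of Lemma~\ref{selberg} for the arc $I'$. Then
\[
G(z'):=\sum_{n<N}\sum_{h=1}^H\gamma_he(hY_n)\,e(h\xi_n\cdot z')
\]
satisfies $|G(z')|\ge N/6$ at all such points $z'$.

The function $\prod_{i=1}^2\big(\sin(\pi z_i/W)/(\pi z_i/W)\big)^2$ is non-negative, and it is $\gg1$ for $|z|\le W/2$. Its Fourier transform is bounded by $W^2$ and supported in $|\xi|\le1/W$. Using $O(1)$ translates of it as majorants and opening the square, we obtain
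\[
\int_{|z'|\ll W}|G(z')|^2\,dz'\ll W^2V_N(\theta)\le N^{2+\eta}.
\]
The set on which $|G|\ge N/6$ thus has area $O(N^\eta)$ in this region. It follows that a $1/H$-separated set of vectors $z$ corresponding to points of $E$ has $O(N^\eta H^2)$ elements. A maximal such set gives the required covering.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm3}}

Let $L$ be the largest integer with $\alpha^L\le WH$. Then $\alpha^{-t}/H\le W\alpha^{-t-L}$, so Proposition~\ref{step} can be applied successively at the levels $t_0$, $t_0+L$, $t_0+2L,\dots$. Since $H\le WN^{-3\eta}$ and $WH/\alpha\le\alpha^L\le N$, for large $N$ each square has at most
\[
N^{-\eta}\alpha^L\le\alpha^{(1-\eta)L}
\]
surviving children.

Initially $E$ is covered by $O(N\alpha^{2t_0})$ squares of side $W\alpha^{-t_0}$. Let $j$ be the least integer with $\eta jL\ge2t_0$. Then $t_0+jL\le C_4N-2$ for large $N$, so $j$ steps are allowed. After these steps we project to the second coordinate and divide by $N$. The set of $b$ for which $(c,Nb)\in E$ for some $c$ has measure
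\[
\ll\alpha^{2t_0}\cdot\alpha^{(1-\eta)jL}\cdot W\alpha^{-t_0-jL}\le W\alpha^{-t_0}.
\]
This bound is summable over the $H$ arcs $I$ and over all powers $N$ of $2$.

By the Borel--Cantelli lemma and Lemma~\ref{spacing}, the following holds for almost every $b\in(0,C_0]$. For all large powers $N$ of $2$ and all $|c|\le C_0$, the set $e^c\Sigma_X$ with $X=\alpha^{C_4N}$ meets every arc $I$, and hence $g_X(e^c)\le7/H$. For general $X$, take the largest such $N$ with $\alpha^{C_4N}\le X$. This gives
\[
g_X(e^c)\ll(\log X)^{-1/3+3\eta}.
\]
Letting $\eta\to0$ and $C_0\to\infty$ along sequences completes the proof. \qed

\end{document}
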